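\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\O{{\mathscr O}}
\def\W{{\mathscr W}}
\def\C{{\mathscr C}}
\def\R{{\mathscr R}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\newtheorem{them}{Theorem}[section]
\newtheorem{pro}[them]{Proposition}
\newtheorem{lem}[them]{Lemma}
\newtheorem{cor}[them]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[them]{Definition}
\newtheorem{nota}[them]{Notation}

\begin{document}

\title[Fano manifolds with smooth elementary contractions]{Fano manifolds of large Picard number whose elementary contractions are smooth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Fano manifold whose elementary contractions are smooth of relative dimension at most $d$ is rational homogeneous, provided that it is not a product and its Picard number is large compared with $d$. Nothing else is assumed about the fibers or the tangent bundle.
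\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

K.~Watanabe \cite{Wa} showed that a $\PP^1$-bundle over a manifold of Picard number one and dimension at least two which has a second smooth fibration by curves is a full flag manifold of type $A_2$, $B_2$ or $G_2$. Occhetta, Sol\'a Conde, Watanabe and Wi\'sniewski \cite{OSWW} then proved that a Fano manifold whose elementary contractions are smooth of relative dimension one is a full flag manifold; see \cite{GS} for a version over any base. Work on higher relative dimension has prescribed the fibers: they are projective spaces in \cite{ORS, RZ} and homogeneous manifolds in \cite{Ka}. Here we allow arbitrary fibers, and prove the following.

\begin{them}\label{MT}
For every $d\geq 1$ there is an integer $N(d)$ with the following property. Let $Z$ be a complex Fano manifold whose elementary contractions are all smooth of relative dimension at most $d$. Assume that $Z$ is not a product of two manifolds of positive dimension. Then
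\begin{enumerate}
\item[{\rm (I)}] the cone of curves of $Z$ is simplicial, and every contraction $Z\to Z'$ is smooth. If $\dim Z'>0$, its relative dimension is bounded in terms of $d$ and $\rho_Z-\rho_{Z'}$.
\end{enumerate}
Moreover,
\begin{enumerate}
\item[{\rm (II)}] if $\rho_Z\geq N(d)$, then $Z$ is a rational homogeneous manifold.
\end{enumerate}
Thus, if products are allowed, $Z$ is the product of a rational homogeneous manifold and of manifolds of Picard number less than $N(d)$.
\end{them}

A hypothesis on $\rho_Z$ is necessary. Every Fano manifold of Picard number one has a smooth elementary contraction, onto a point. Kanemitsu \cite{Ka} found a non-homogeneous sevenfold with two $\PP^2$-bundle structures. For $\rho_Z=2$ even the fibers can be non-homogeneous. Indeed, for $2\leq k\leq n-1$, consider the pairs $U\subset H$ of an isotropic $k$-space and a hyperplane in a symplectic space of dimension $2n$. They form a projective bundle over the symplectic Grassmannian, and the second projection is smooth with odd symplectic Grassmannians as fibers.

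A second motivation is the conjecture of Campana and Peternell \cite{CP} that Fano manifolds with nef tangent bundle are homogeneous. The elementary contractions of such manifolds are smooth \cite{DPS, SW}. A proof of the conjecture is given in the recent preprint \cite{JL} of Jiang and Li, where the case of Picard number one supplies the homogeneity of the fibers. Theorem~\ref{MT} shows that, when the Picard number is large, smoothness alone forces the homogeneity of both the fibers and the total space. In this respect it resembles Tits' theorem on spherical buildings of higher rank \cite{Ti}. We use no result of \cite{JL}. Our constant $N(d)$ comes from the boundedness of Fano manifolds and is very large. We do not know whether $N(d)=3$ works, nor whether $\dim Z$ is bounded in terms of $d$ when $\rho_Z<N(d)$.

The paper proceeds as follows. In Section~2 we show that all contractions are smooth, and attach a Cartan matrix and a graph to $Z$. In Section~3 we deduce a trace identity from the invertibility of the Seidel operator. It implies that the proper principal submatrices of the Cartan matrix are of finite type, and this gives (I). Traces of divisors, and the lowering of degrees by changing sections, are used for related purposes in \cite{JL, RZ}. Sections~4 and~5 contain the main new argument. We move a pointed fiber $(F,y)$ along the other fibrations, and pass to the locus where it is most degenerate. This locus has large dimension. If the orbit of $y$ under $\Aut(F)$ is not open, the Kodaira--Spencer map places a weight of $T_yF$ inside a globally generated bundle of bounded rank. A variant of the Bloch--Gieseker argument \cite{BG} shows that this is impossible (Proposition~\ref{key}). In Section~6 we glue the resulting homogeneous pieces by means of flag bundles, as in \cite{OSW, Ka}.

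We work over the complex numbers. Varieties are irreducible, cohomology has rational coefficients, and $\PP(N)$ parametrizes rank one quotients of $N$. Pull-backs of classes are often omitted from the notation.

\section{A part of Theorem~\ref{MT}~(I) and the graph of $Z$}

Fano manifolds are simply connected, and those of a given dimension form a bounded family \cite{KMM}. Let $f:Z\to Z'$ be a smooth contraction of a Fano manifold. Then $Z'$ and every fiber $F$ are Fano \cite[Corollary~2.9]{KMM}. By Deligne's degeneration theorem, a homogeneous basis of $H^*(F)$ lifts to a basis of $H^*(Z)$ over $H^*(Z')$. In particular $N_1(F)$ is the kernel of $f_*:N_1(Z)\to N_1(Z')$.

\begin{defi}
A Fano manifold is \emph{of type $(S)$} if its elementary contractions are smooth. It is \emph{of type $(S_d)$} if, in addition, their relative dimensions are at most $d$.
\end{defi}

\begin{nota}
For $Z$ of type $(S)$ we use the following notation.
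\begin{itemize}
\item $p_i:Z\to Z^i$ $(i\in I)$: the elementary contractions. Their fibers are the \emph{$i$-fibers}, and a union of $i$-fibers is \emph{$i$-saturated}.
\item $T_i$: the relative tangent bundle of $p_i$, and $\alpha_i:=c_1(T_i)$.
\item $\ell_i$: the class of a rational curve in an $i$-fiber $F$ with $-K_F\cdot\ell_i\leq\dim F+1$.
\item $c_{ij}:=\alpha_i\cdot\ell_j$, and $C_K:=(c_{ij})_{i,j\in K}$ for $K\subset I$.
\item $\C_s$, for a word $s=(j_1,\dots,j_n)$ in $I$: the manifold of chains $(z_0,\dots,z_n)$ with $p_{j_k}(z_{k-1})=p_{j_k}(z_k)$. The projection to $z_0$ is smooth, with connected fibers $\C_s(z_0)$.
\end{itemize}
\end{nota}

The next statement is known when the tangent bundle is nef or the fibers are homogeneous; see \cite{SW, Ka}.

\begin{pro}\label{str}
Let $Z$ be of type $(S)$ and $J\subset I$.
\begin{enumerate}
\item There is a smooth contraction $p_J:Z\to Z^J$ whose fibers are the classes of the equivalence relation generated by the $j$-fibers, $j\in J$.
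\item The $\ell_i$ form a basis of $N_1(Z)$, and $p_J$ contracts the face spanned by the $\ell_j$, $j\in J$.
\item $Z^J$ and the fibers of $p_J$ are of type $(S)$, with index sets $I\setminus J$ and $J$.
\end{enumerate}
\end{pro}

\begin{proof}
(1) Fix $z\in Z$. Choose a word $s$ in $J$ such that the set $V$ of endpoints of $\C_s(z)$ has maximal dimension. Being irreducible and closed, $V$ is $j$-saturated for every $j\in J$, so it is the class of $z$. Its singular locus is saturated too, hence empty. The normal bundle $N$ of $V$ descends along each $p_j$, so it becomes trivial on $\C_s(z)$. Thus $N$ is numerically flat, and $V$ is Fano by adjunction. By \cite[Theorem~1.18]{DPS}, $N$ is an iterated extension of flat bundles. Hence it is trivial.

The deformations of $V$ are therefore unobstructed, and they fiber an analytic neighborhood of $V$ over a polydisc. This fibration contracts the nearby $j$-fibers, so the nearby deformations are saturated. For $z'$ near $z$, the endpoints of $\C_s(z')$ fill a variety of dimension at least $\dim V$. Hence these deformations are equivalence classes. It follows that $z\mapsto[V]$ is a smooth morphism onto a component of the Hilbert scheme.

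(2) A divisor of degree zero on all $\ell_j$, $j\in J$, becomes trivial on $\C_s(z)$. So the face contracted by $p_J$ has the same linear span as these $\ell_j$. Suppose that $\sum_{J}a_j\ell_j=\sum_{J'}a_j\ell_j$ is a minimal linear relation, with $a_j>0$ and $J\cap J'=\emptyset$. The face contracted by $p_J$ then contains every $\ell_k$ with $k\in J'$. By minimality $J'=\{k\}$, which contradicts the extremality of $\ell_k$.

(3) The elementary contractions in question are the maps $Z^J\to Z^{J\cup\{i\}}$ and the restrictions of the $p_j$.
\end{proof}

We call the fibers of $p_J$ the \emph{$J$-residues}, and write $Z_J$ for any one of them. Let $T_J$ be the relative tangent bundle of $p_J$, and let $(\omega_i)$ be the basis of $H^2(Z)$ dual to $(\ell_i)$. Note that $(p_J,p_K)$ is finite when $J\cap K=\emptyset$.

\begin{lem}\label{meet}
Let $Z$ be of type $(S)$. A subvariety of codimension $c$ meets every $K$-residue, for some $K\subset I$ with $|K|\leq c$.
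\end{lem}

\begin{proof}
A proper subvariety fails to be $i$-saturated for some $i$, and its $i$-saturation is a variety of smaller codimension. Repeat this at most $c$ times.
\end{proof}

\begin{pro}\label{prod}
Let $Z$ be of type $(S)$.
\begin{enumerate}
\item For $i\neq j$ we have $c_{ij}\leq0$. Equality holds if and only if the $\{i,j\}$-residues are products, and then $c_{ji}=0$.
\item If $I=J\sqcup K$ and $c_{jk}=0$ for all $j\in J$ and $k\in K$, then $Z\cong Z^J\times Z^K$.
\end{enumerate}
\end{pro}

\begin{proof}
(1) We may assume $I=\{i,j\}$. Let $G$ be the fiber over a general $y\in Z^j$. The map $T_i|_G\to T_yZ^j\otimes\O_G$ is generically injective, so $c_{ij}\leq 0$. For a product we clearly have equality.

Suppose $c_{ij}=0$. Then the map above identifies $T_i|_G$ with a constant subbundle. We obtain a distribution on an open set $U\subset Z^j$, of which the images of the $i$-fibers are leaves. So all $i$-fibers meeting $G$ have the same image. The preimage of this image is saturated for $i$ and $j$, hence equals $Z$. Thus $Z\to Z^i\times Z^j$ is finite, surjective, and \'etale over $Z^i\times U$. Its ramification divisor is a union of $j$-fibers. But every $j$-fiber is finite, hence generically \'etale, over $Z^i$. So there is no ramification, and the map is an isomorphism.

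(2) We use induction on $\rho_Z$. By (1) we may assume $|J|\geq2$. For $j\in J$, the $(K\cup\{j\})$-residues are products. So each $j$-fiber maps isomorphically onto a fiber of $Z^K\to Z^{K\cup\{j\}}$. The image and the ramification locus of the finite map $Z_J\to Z^K$ are then $j$-saturated for every $j\in J$. Hence this map is surjective and \'etale, so it is an isomorphism.
\end{proof}

Let $\Gamma(Z)$ be the graph on $I$ in which $i\neq j$ are adjacent when $c_{ij}\neq0$. It is connected exactly when $Z$ is not a product. The graph of a $J$-residue is the induced subgraph on $J$.

\section{Computation of traces and proof of Theorem~\ref{MT}~(I)}

Let $f:Z\to Z'$ be a smooth contraction of a Fano manifold, and let $e_1,\dots,e_b$ be a homogeneous basis of $H^*(Z)$ over $H^*(Z')$. For $D\in H^2(Z)$, write $De_k=\sum_l e_l\,f^*m_{lk}$ and put
\[
E_f(D):=\frac1b\sum_k m_{kk}\in H^2(Z').
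\]
Odd classes are counted without sign, since the Euler number of the fiber may vanish. The pull-back of $bE_f(D)$ by a map $\PP^1\to Z'$ is the trace of $D$ on the free $H^*(\PP^1)$-module $H^*(\PP^1\times_{Z'}Z)$. Since rational curves span $N_1(Z')$, the class $E_f(D)$ is independent of the basis. We have $E_ff^*={\rm id}$, and a product basis shows that $E_{g\circ f}=E_gE_f$.

\begin{pro}\label{trace}
We have $E_f(c_1(T_{Z/Z'}))=0$.
\end{pro}

\begin{proof}
Let $W\to\PP^1$ be a base change of $f$. Let $\iota:F\to W$ be a fiber, $h$ its class, and $\alpha=c_1(T_{W/\PP^1})$. Choose a graded splitting $H^*(W)=V\oplus hV$ with $V\cong H^*(F)$.

Consider the small quantum product of $W$, in which a curve class $\beta$ has weight $Q^{h\cdot\beta}t^{\alpha\cdot\beta}$. Since $\alpha+nh$ is ample for $n\gg0$, it is defined over $\QQ[t^{\pm1}][Q]/(Q^2)$. It is graded, with $\deg t=2$ and $\deg Q=4$. Write $H_0+QH_1$ and $M_0+QM_1$ for quantum multiplication by $h$ and by $\alpha$. These operators commute. By the divisor axiom, $H_0$ is the cup product with $h$, and $M_1=t\partial_tH_1$. In block form we thus have
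\[
H_0=\begin{pmatrix}0&0\\1&0\end{pmatrix},\qquad
M_0=\begin{pmatrix}a&0\\a'&a\end{pmatrix},\qquad
H_1=\begin{pmatrix}u&S\\ *&*\end{pmatrix}.
\]
The operators $S$ and $a'$ on $V[t^{\pm1}]$ have degree zero. So $\det S$ and $\Tr a'$ do not depend on $t$. Since $\alpha$ is positive on curves in fibers, $(\Tr a')h$ is the classical trace of $\alpha$ which we have to compute.

The operator $S$ is given by
\[
\int_F (Sv)v'=\sum_{h\cdot\beta=1}\langle\iota_*v,\iota_*v'\rangle_\beta\,t^{\alpha\cdot\beta}.
\]
It is the Seidel operator of $W\to\PP^1$, viewed as a Hamiltonian fibration with monotone fiber. This operator is invertible \cite{Se, Mc}. The first row of the identity $[H_0,M_1]+[H_1,M_0]=0$ reads
\[
t\partial_tS=Sa'+[u,a],\qquad Sa=aS.
\]
Therefore $\Tr a'=\Tr(S^{-1}t\partial_tS)=t\partial_t\log\det S=0$.
\end{proof}

\begin{lem}\label{gamma}
Let $Z$ be of type $(S)$, $K\subset I$ and $k\in I\setminus K$. There is a class
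\[
\gamma=\ell_k+\sum_{i\in K}t_i(K,k)\,\ell_i,\qquad t_i(K,k)\geq0,
\]
with $\alpha_i\cdot\gamma=0$ for all $i\in K$, and with the following properties. Let $W$ be the manifold of Picard number two obtained from a $(K\cup\{k\})$-residue by contracting $K\setminus\{i\}$.
\begin{enumerate}
\item The relative anticanonical class of the contraction of $W$ indexed by $i$ is a positive multiple of $\omega_i-t_i(K,k)\omega_k$.
\item If $i$ is connected to $k$ inside $K\cup\{k\}$, then $t_i(K,k)>0$ and $W$ is not a product.
\end{enumerate}
\end{lem}

\begin{proof}
Define $\gamma$ by $D\cdot\gamma=p_K^*E_{p_K}(D)\cdot\ell_k$. Since $E_{p_K}p_K^*={\rm id}$, it has the form $\ell_k+\sum_K t_i\ell_i$. For $i\in K$, the map $p_K$ factors through $p_i$, so $\alpha_i\cdot\gamma=0$ by Proposition~\ref{trace}.

The class in (1) is $a\omega_i-b\omega_k$ with $a>0$. By Proposition~\ref{prod}, $b\geq0$, and $b=0$ exactly when $W$ is a product. Proposition~\ref{trace} applied to $W$ gives $at_i-b=0$. This proves (1) and $t_i\geq0$. If $t_i=0$, then $\alpha_i\cdot\gamma=0$ forces all neighbors of $i$ to have coefficient zero in $\gamma$. This proves (2).
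\end{proof}

We recall Vinberg's trichotomy \cite[Theorem~4.3]{Kac}. Let $C$ be an indecomposable matrix with non-positive off-diagonal entries and symmetric zero pattern. If $Ct\geq0$ and $Ct\neq0$ for some vector $t\geq0$, then $C$ is \emph{of finite type}. That is, $C$ is invertible and all entries of $C^{-1}$ are positive. All principal minors of $C$, and hence of $C^{-1}$, are then positive. A decomposable matrix is of finite type if its blocks are.

\begin{cor}\label{fin}
Let $Z$ be of type $(S_d)$ with $\Gamma(Z)$ connected. Then $C_K$ is of finite type for every $K\subsetneq I$. Each vertex of $\Gamma(Z)$ has at most $(d+1)^2+1$ neighbors.
\end{cor}

\begin{proof}
We may assume that $K$ is connected. Take $k\notin K$ adjacent to $K$, and put $t=(t_i(K,k))_i$. Then $t>0$, and $C_Kt=(-c_{ik})_i$ is non-negative and non-zero. This proves the first claim.

Now let $K\neq I$ consist of a vertex $i$ and $s$ of its neighbors $j$. From $C_Kt\geq0$ we get $(d+1)t_j\geq t_i$ and $(d+1)t_i\geq\sum_jt_j$. So $s\leq(d+1)^2$.
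\end{proof}

The following completes the proof of Theorem~\ref{MT}~(I).

\begin{pro}\label{bound}
Let $Z$ be of type $(S_d)$ with $\Gamma(Z)$ connected, and let $K\subsetneq I$. Then $\dim Z_K$ is bounded in terms of $d$ and $|K|$.
\end{pro}

\begin{proof}
All constants below depend only on $d$ and $|K|$. Since $c_{ij}c_{ji}<c_{ii}c_{jj}\leq(d+1)^2$ for $i\neq j$ in $K$, there are finitely many possibilities for $C_K$. On $Z_K$, the ample class $\omega=\sum_K\omega_i$ is a positive combination of the $\alpha_i$. So there is $\varepsilon>0$ such that every non-constant $g:\PP^1\to Z_K$ satisfies $\alpha_i\cdot g\geq\varepsilon\,\omega\cdot g$ for some $i\in K$. For this $i$ we have $1\leq\alpha_i\cdot g\leq(d+1)\,\omega\cdot g$.

Among the lifts of $p_i\circ g$ to $Z_K$, let $g'$ minimize $\alpha_i\cdot g'$. Then $\alpha_i\cdot g'\leq0$. Otherwise $g'$ would deform as a lift with one value fixed, and bend-and-break would give a lift of smaller degree. The classes of $g$ and $g'$ differ by a multiple of $\ell_i$, so
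\[
\omega\cdot g'\leq\Bigl(1-\frac{\varepsilon}{d+1}\Bigr)\,\omega\cdot g.
\]
Also, $g(x)$ and $g'(x)$ lie in the same $i$-fiber for each $x\in\PP^1$. After $O(\log(2+\omega\cdot g))$ such steps the map is constant. Hence any two points of $g(\PP^1)$ are joined by a chain of $O(\log(2+\omega\cdot g))$ fibers.

Let $n$ be the least length of a word $s$ whose chains join every pair of points of $Z_K$. In a general such chain, consecutive points are joined by a free rational curve of bounded degree in their common fiber \cite{KMM}. These curves are free in $Z_K$, so the chain they form can be smoothed \cite[II.7]{Ko}. Thus two general points of $Z_K$ lie on a rational curve of $\omega$-degree $O(n)$. It follows that $n=O(\log(2+n))$. So $n$ is bounded, and $\dim Z_K\leq dn$.
\end{proof}

\section{Families of pointed fibers}

A \emph{pointed family} is a smooth projective morphism $\pi:\W\to V$ with Fano fibers, together with a section $\sigma$. We call it \emph{triangular} if it is associated with a principal $B$-bundle on $V$. Here $B$ is a connected solvable linear group which acts on a pointed fiber $(F,y)$ and fixes $y$. A character $w$ of $B$ then defines a line bundle $M_w$ on $V$, whose first Chern class we also denote by $w$.

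We shall use the following remark. Given a bounded family of closed subsets of a projective variety, a general hypersurface of large degree $\delta$ contains no positive-dimensional component of any of them. Indeed, containing such a component imposes more than $\delta$ conditions. All complete intersections below are general and of large degrees.

\begin{lem}\label{deep}
Consider a pointed family of relative dimension $m$ over a projective variety $G$. Let $x\in G$ be a point where the automorphism group of the pointed fiber has maximal dimension. Then there are a projective variety $V$ and a finite morphism $V\to G$ such that
\begin{enumerate}
\item the image contains $x$, and its codimension is bounded in terms of $m$, and
\item the induced family over $V$ is triangular.
\end{enumerate}
\end{lem}

\begin{proof}
By boundedness, pointed Fano $m$-folds embedded by a fixed large multiple of the anticanonical class are parametrized by finitely many quasi-projective schemes. Each such scheme $\mathscr H$ carries an action of some $GL_N$, whose orbits are the isomorphism classes. Our family gives an equivariant map from a principal $GL_N$-bundle over $G$ to one $\mathscr H$.

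Let $O$ be the orbit corresponding to $x$. The orbits in its boundary have larger stabilizers, so the map misses them. Hence the locus in $G$ corresponding to $O$ is closed. A reduced component $G'$ through $x$ has codimension at most $\dim\mathscr H$. Over $G'$ the family is associated with a principal bundle $P$ under the stabilizer of a point of $O$. Let $B$ be a Borel subgroup of the identity component of this stabilizer. Then $P/B\to G'$ is smooth and projective. Take for $V$ a component, dominating $G'$, of a complete intersection in $P/B$ which is finite over $G'$.
\end{proof}

\begin{lem}\label{theta}
Let $\pi:\W\to V$ be triangular of relative dimension $m$, and put $L=c_1(T_\pi)-\pi^*\sigma^*c_1(T_\pi)$. For each weight $w$ of $B$ on $T_yF$, there are $\theta\in H^{2m}(\W)$ and a rational number $\kappa>0$ with
\[
\pi_*\theta=1,\qquad L\theta=-\kappa w\,\theta .
\]
\end{lem}

\begin{proof}
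Let $T\subset B$ be a maximal torus. There is a ring homomorphism $H_T^*(F)=H_B^*(F)\to H^*(\W)$. The class $L$ is the image of $-K_F$, linearized so as to have weight zero at $y$. We take for $\theta$ the image of the class of a suitable $T$-fixed point $z$.

If $w=0$, let $z=y$. Otherwise, consider the fixed component of $(\ker w)^\circ$ through $y$. By the Bia\l ynicki-Birula decomposition, it contains a $T$-stable curve through $y$ whose normalization has a positive multiple of $w$ as its tangent weight there. Let $z$ be the other end of this curve. Since $-K_F$ is ample, its weight at $z$ is a negative multiple of $w$.
\end{proof}

\begin{nota}\label{fam}
Let $Z$ be of type $(S)$, $i\in I$ and $J\subset I\setminus\{i\}$. Let $G$ be a $J$-residue and $V\to G$ a morphism.
\begin{itemize}
\item $\pi:\W_V=V\times_{Z^i}Z\to V$, with its tautological section $\sigma$: the \emph{family of $i$-fibers} over $V$. The normal bundle of $\sigma$ is $T_i|_V$.
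\item $Y$: the image under $p_J$ of the $(J\cup\{i\})$-residue containing $G$. It has Picard number one.
\item $\phi:\W_V\to Y$: the natural map. It is finite on the fibers of $\pi$, and it contracts $\sigma$ to a point.
\end{itemize}
The class $\alpha_i-c_{ii}\omega_i$ comes from $Z^i$, and $\omega_i|_G=0$. Hence the class $L$ of Lemma~\ref{theta} equals $c_{ii}\omega_i$. It is the pull-back of an ample class on $Y$.
\end{nota}

\begin{lem}\label{two}
Let $Z$ be of type $(S)$ with $I=\{i,j\}$, and assume that $Z$ is not a product. Then $\dim Z^i$ is bounded in terms of $D=\dim Z^j$.
\end{lem}

\begin{proof}
Take $J=\{j\}$, so that $Y=Z^j$. The $i$-fibers have dimension $m\leq D$. Choose $V\to G$ by Lemma~\ref{deep}. Since $L^{D+1}=0$, Lemma~\ref{theta} gives $w^{D+1}=0$ for each of the $m$ weights $w$. Their sum is $\alpha_i|_V$, which is anti-ample because $c_{ij}<0$. Hence $\dim V\leq mD$. This bounds $\dim G$, and so $\dim Z$.
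\end{proof}

\begin{pro}\label{large}
Let $Z$ be of type $(S)$ with $\Gamma(Z)$ connected, and let $i\in I$. Then $\rho_Z$ is bounded in terms of $D=\dim Z^{I\setminus\{i\}}$.
\end{pro}

\begin{proof}
Choose connected sets $\{i,j\}=K_2\subset K_3\subset\dots\subset K_{\rho_Z-1}$ with $|K_s|=s$. For $K=K_s$, let $W$ be obtained from a $K$-residue by contracting $K\setminus\{i,j\}$. By Lemma~\ref{gamma}, $W$ is not a product. Since $W^j$ is finite over $Z^{I\setminus\{i\}}$, Lemma~\ref{two} bounds $\dim W$ in terms of $D$.

Let $(c'_{ab})$ be the matrix of $W$, and write $C_K^{-1}=(n_{ab})$. By Lemma~\ref{gamma},
\[
r_K:=\frac{c'_{ij}c'_{ji}}{c'_{ii}c'_{jj}}
=t_i(K\setminus\{j\},j)\;t_j(K\setminus\{i\},i)
=\frac{n_{ij}n_{ji}}{n_{ii}n_{jj}} .
\]
So $0<r_K<1$ by Corollary~\ref{fin}, and the denominator of $r_K$ is bounded. It suffices to show that $r_K$ increases strictly with $s$.

Add the next vertex $k$ to $K$. Let $t$ and $t'$ be the coefficient vectors given by Lemma~\ref{gamma} for $(K\setminus\{j\},j)$ and $(K\cup\{k\}\setminus\{j\},j)$. On the indices in $K\setminus\{j\}$ we have
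\[
C_{K\setminus\{j\}}(t'-t)=(-c_{ak}t'_k)_a,\qquad t_k'>0.
\]
Hence $t_i'\geq t_i$, with strict inequality if $k$ is connected to $i$ by a path in $K\cup\{k\}$ avoiding $j$. The same holds with $i$ and $j$ exchanged. One of these two paths exists.
\end{proof}

\begin{pro}\label{fibers}
In Notation~\ref{fam}, let $Z$ be of type $(S_d)$ and let $J\cup\{i\}$ be connected. Fix $c\geq0$, and assume that $|J|$ is sufficiently large in terms of $d$ and $c$. Then there is a finite set $Y_0\subset Y$ outside which all fibers of $\phi:\W_G\to Y$ have dimension less than $\dim G-c$.
\end{pro}

\begin{proof}
We may assume $I=J\cup\{i\}$. Write $G_y$ for the fiber of $p_J$ over $y\in Y$. Suppose that $\dim\phi^{-1}(y)\geq\dim G-c$. The fiber $\phi^{-1}(y)$ is finite over $G$, with image $G\cap p_i^{-1}p_i(G_y)$. By Lemma~\ref{meet}, this image meets every $K$-residue of $G$, for some $K\subset J$ with $|K|\leq c$.

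Put $f=p_{K\cup\{i\}}$. Then $f(G)\subset f(G_y)$. The map $Z^K\to Z^{K\cup\{i\}}\times Y$ is finite, so all the varieties $f(G_{y'})$ have the same dimension $e=\dim G-\dim Z_K$. Thus $f(G)=f(G_y)$. This is a closed condition on $y$. It remains to show that it cannot hold along a curve in $Y$.

Let $H$ be ample on $Z^{K\cup\{i\}}$, and push $H^{e+1}$ forward from $Z^K$ to $Y$. The resulting divisor class has degree zero on a curve exactly when $f(G_y)$ is constant along that curve. Since $\rho_Y=1$, constancy along one curve implies constancy on $Y$. Then $f(G)=Z^{K\cup\{i\}}$, and so $\dim Y\leq\dim Z_{K\cup\{i\}}$. For large $|J|$, this contradicts Propositions~\ref{bound} and \ref{large}.
\end{proof}

\section{Weights of the relative tangent bundles}

The $i$-fibers are not known to be immersed in $Y$, so we cannot regard $T_i|_G$ as a subbundle of a trivial bundle. The next proposition supplies the negativity that we need in place of this.

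\begin{pro}\label{key}
In Notation~\ref{fam}, let $Z$ be of type $(S_d)$ and let $J\cup\{i\}$ be connected. Assume that
\begin{enumerate}
\item $V$ is a projective variety, finite over $G$, with $\dim V\geq\dim G-c$,
\item $\W_V\to V$ is triangular, and $w$ is a weight of $T_yF$, and
\item $N$ is a globally generated bundle of rank $r\geq1$ on an open set $V^\circ\subset V$ whose complement has codimension greater than $d+r$.
\end{enumerate}
If $|J|$ is sufficiently large in terms of $d$, $c$ and $r$, then $M_w|_{V^\circ}$ is not a subbundle of $N$.
\end{pro}

\begin{proof}
Put $m=\dim F$. Since $\dim G\geq|J|$, we may assume $\dim V\geq m+r$. Let $X\subset V$ be a complete intersection of dimension $m+r$. It lies in $V^\circ$. Apply Proposition~\ref{fibers} with $c+m+r$ in place of $c$. Each hypersurface lowers the dimension of every positive-dimensional fiber, so $\phi:\W_X\to Y$ is finite over the complement of a finite set $Y_0$. Let $H$ be ample on $X$. As $X$ may be singular, we use intersection cohomology.

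\emph{Step 1. We have $\int_Xc_m(T_i)H^r\neq0$.}

Cut $X$ by multiples of $H$ down to a variety $X'$ of dimension $m$. Put $\W'=\W_{X'}$, so that $\dim\W'=2m$ and $IC_{\W'}=\pi^*IC_{X'}[m]$.

We claim that $R\phi_*IC_{\W'}$ is perverse. This is clear outside $Y_0$. A fiber $\Sigma$ over a point of $Y_0$ is finite over $X'$. The sheaf $\mathscr H^j(IC_{X'})$ vanishes for $j<-m$, and its support has dimension at most $-j$. Hence $H^k(\Sigma,\pi^*IC_{X'})=0$ for $k>m$, that is, $H^k(\Sigma,IC_{\W'})=0$ for $k>0$. The claim follows by self-duality.

By Saito's direct image theorem \cite[Th\'eor\`eme~5.3.1]{Sa}, the intersection pairing polarizes this perverse direct image. So the Hodge--Riemann relations hold on $IH^*(\W')$ with respect to $L$. The class $[\sigma]\in IH^{2m}(\W')$ is rational of type $(m,m)$. It is non-zero, since $[\sigma]\cdot\pi^*H^m>0$. It is primitive, since $L[\sigma]=0$. Therefore $\int_{X'}c_m(T_i)=[\sigma]^2\neq0$.

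\emph{Step 2. $M_w$ is not a subbundle of $N$.}

Suppose that it is. Put $P=\W_X\times_X\PP(N|_X)$, which has dimension $2m+2r-1$. Let $\zeta=c_1(\O_{\PP(N)}(1))$. The map $\phi$ and the sections of $N$ define a morphism
\[
\psi:P\to Y\times\PP^n ,
\]
which is finite outside $Y_0\times\PP^n$. Take $\theta$ and $\kappa$ as in Lemma~\ref{theta}. The class $\eta=\zeta+L/\kappa$ is the pull-back of an ample class on $Y\times\PP^n$. Consider
\[
u=\theta\cdot c_{r-1}\bigl((N/M_w)^\vee\otimes\O(1)\bigr),
\]
which has degree $\dim P-1$ and integral $1$ on the fibers of $P\to X$. We have
\[
\eta u=(\zeta-w)u=\theta\cdot c_r(N^\vee\otimes\O(1))=0 .
\]

By the decomposition theorem \cite{BBD}, $R\psi_*IC_P=\mathscr K_1\oplus\mathscr K_2$. Here $\mathscr K_2$ collects the summands supported in $Y_0\times\PP^n$, and $\mathscr K_1$ is perverse because $\psi$ is finite elsewhere. By hard Lefschetz, $\eta$ is injective on $H^{-1}(\mathscr K_1)$. So the image of $u$ in $IH^*(P)$ lies in $H^{-1}(\mathscr K_2)$, on which $L$ acts as zero. Thus $wu=-Lu/\kappa=0$ in $IH^*(P)$.

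On the other hand, $c_m(T_i)|_X$ is the product of the weights of $T_yF$, so it is divisible by $w$. Hence
\[
\int_Xc_m(T_i)H^r=\int_Pu\,c_m(T_i)H^r=0,
\]
which contradicts Step~1.
\end{proof}

\begin{pro}\label{hom}
For all $d$ and $k$ there is an integer $M=M(d,k)$ with the following property. Let $Z$ be of type $(S_d)$ with $\Gamma(Z)$ connected, and let $K\subsetneq I$ with $|K|\leq k$. Assume that each $i\in K$ satisfies one of the following conditions.
\begin{enumerate}
\item[{\rm (a)}] There are $J_0\subset J\subset I\setminus\{i\}$ such that $J\cup\{i\}$ is connected and $|J|\geq M$. The set $J_0$ neither meets nor is adjacent to $K$, and the fibers of $Z^{J_0}\to Z^J$ are rational homogeneous.
\item[{\rm (b)}] There are disjoint, non-adjacent sets $J,J'\subset I\setminus\{i\}$ such that $J\cup\{i\}$ and $J'\cup\{i\}$ are connected and $|J|,|J'|\geq M$.
\end{enumerate}
Then all $K$-residues are rational homogeneous.
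\end{pro}

\begin{proof}
Here ``bounded'' means bounded in terms of $d$ and $k$. Consider the pointed family $Z\times_{Z^K}Z\to Z$. Its relative dimension is bounded by Proposition~\ref{bound}. Choose $z\in Z$ such that the pointed residue $(A,z)$ has an automorphism group of maximal dimension. The kernel of the connecting map
\[
\partial:T_zA\to H^1(A,T_A\otimes\mathfrak m_z)
\]
is the tangent space of the orbit of $z$ under $\Aut^\circ(A)$. We first show that $\partial(T_{i,z})=0$ for every $i\in K$.

Suppose that this fails for $i$. Let $G$ be the $J$-residue through $z$ in case (a), and the $(J\cup J')$-residue through $z$ in case (b). Apply Lemma~\ref{deep} to the family of $K$-residues over $G$, at the point $z$. We obtain $V\to G$ and a connected solvable group $B$ acting on $(A,z)$. Since $B$ preserves the $i$-fiber through $z$, the family of $i$-fibers over $V$ is triangular as well.

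Let $\R$ be the bundle on $V$ associated with the $B$-module $H^1(A,T_A\otimes\mathfrak m_z)$. Its rank $r$ is bounded. The Kodaira--Spencer map of the pointed family is a bundle map
\[
\mathrm{ks}:T_Z|_V\to\R,
\]
whose restriction to $T_K$ is associated with $\pm\partial$. A $B$-stable line in $\partial(T_{i,z})$ gives a line subbundle $M_w\subset\R$. It lies in the image of $\mathrm{ks}$ at every point, and $w$ is a weight of $T_{i,z}$.

Consider the three maps to $\R$ from $T_Z$, from $T_J$ and from $T_J\oplus M_w$. If the rank of one of them drops along a subvariety of codimension at most $d+r$, replace $V$ by that subvariety. This can happen at most $3r$ times. So $\dim G-\dim V$ stays bounded, and the three ranks become constant on an open set $V^\circ$ whose complement has codimension greater than $d+r$. On $V^\circ$, let $N_1\subset N$ be the images of $T_J$ and $T_Z$. Then $M_w$ is a subbundle of $N$. Moreover, it is a subbundle of either $N_1$ or $N/N_1$.

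\emph{Case} (a). The $(K\cup J_0)$-residues are products by Proposition~\ref{prod}, so $\mathrm{ks}$ vanishes on $T_{J_0}$. Thus $N$ is a quotient of the pull-back of $T_{Z^{J_0}}$. On the homogeneous manifold $\bar G=p_{J_0}(G)$, the latter bundle is an extension of a trivial bundle by $T_{\bar G}$. Since $H^1(T_{\bar G})=0$ \cite{De}, it is globally generated. So $N$ is globally generated, which contradicts Proposition~\ref{key} when $M$ is large.

\emph{Case} (b). Here $G\cong Z_J\times Z_{J'}$. The bundle $T_J$ is trivial on the $J'$-residues, and $T_Z/T_J$ is trivial on the $J$-residues. If $M_w\subset N_1$, replace $V$ by a component of a general non-empty fiber of $V\to Z^{J'}$. Then $V$ is finite over a $J'$-residue, with image of bounded codimension. The complement of $V^\circ$ still has codimension greater than $d+r$, and $N_1$ is globally generated. This contradicts Proposition~\ref{key} for $J'$. If $M_w\subset N/N_1$, use $V\to Z^J$ in the same way to contradict Proposition~\ref{key} for $J$.

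Hence every $T_i$ with $i\in K$ is tangent to the orbit of $z$. This orbit is closed, because its dimension is minimal. So it is $i$-saturated for all $i\in K$, and it equals $A$. Thus $A$ is a homogeneous Fano manifold, that is, rational homogeneous.

Since $H^1(T_A)=0$, the general pointed $K$-residue is isomorphic to $(A,z)$. A non-isomorphic one would lie in the boundary of the corresponding orbit in $\mathscr H$, and would have a larger automorphism group. This is excluded by the choice of $z$.
\end{proof}

\section{Proof of Theorem~\ref{MT}~(II)}

We first find a homogeneous residue of large Picard number.

\begin{pro}\label{path}
For all $d$ and $k$ there is an integer $l(d,k)$ with the following property. Let $Z$ be of type $(S_d)$, and let $\Gamma(Z)$ be a path. Let $K$ be an interval of at most $k$ vertices with at least $l(d,k)$ vertices on each side. Then the $K$-residues are rational homogeneous.
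\end{pro}

\begin{proof}
We use induction on $k$, for all $d$ at once. The case $k=1$ is Proposition~\ref{hom}~(b). Number the vertices along the path. Let $K=[a,b]$ with $a<b$, and put $M=M(d,k)$. We check condition (a) for each $i\in K$, using
\[
\begin{array}{lll}
J=[a-M,\,i-1], & J_0=[a-M,\,a-2] & \text{if } i<b,\\
J=[b+1,\,b+M], & J_0=[b+2,\,b+M] & \text{if } i=b.
\end{array}
\]

By Proposition~\ref{bound}, $Z^{J_0}$ is of type $(S_{d'})$, where $d'$ depends only on $d$ and $k$. Its graph is connected, since by Lemma~\ref{gamma} no contraction of $Z$ onto a manifold of Picard number two has a product as its target. By Proposition~\ref{prod}, two vertices separated in $\Gamma(Z)$ by a vertex outside $J_0$ are not adjacent in $\Gamma(Z^{J_0})$. So this graph is again a path.

The fibers of $Z^{J_0}\to Z^J$ are the residues of $Z^{J_0}$ for the interval $J\setminus J_0$, which has at most $k-1$ vertices. By induction they are rational homogeneous, once $l(d,k)\geq M+l(d',k-1)$.
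\end{proof}

\begin{pro}\label{glue}
Let $Z$ be of type $(S)$, with $\Gamma(Z)$ connected and $\rho_Z\geq3$. If all $K$-residues with $|K|\leq3$ are rational homogeneous, then so is $Z$.
\end{pro}

\begin{proof}
For connected $K$ with $|K|=2$ or $3$, the group $G_K=\Aut^\circ(Z_K)$ is simple. The elements of $K$ are the marked nodes of its Dynkin diagram. By \cite{De}, a simple adjoint group acting transitively on a projective manifold of Picard number at least two is its whole connected automorphism group. So, for an edge $K$ inside a connected triple $K'$, the stabilizer of $Z_K$ in $G_{K'}$ maps onto $G_K$.

For an $i$-fiber $F$, choose an edge $K\ni i$. Let $G_i\subset\Aut^\circ(F)$ be the image of the stabilizer of $F$ in $G_K$. It is simple and transitive on $F$. It does not depend on $K$, because any two edges at $i$ lie in a connected triple. These groups form a locally trivial family over $Z^i$.

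For $z\in F$, call the simple factors of the adjoint semisimple quotient of the stabilizer of $z$ in $G_i$ the \emph{factors at $i$}. Since $Z$ is simply connected, each of them defines a bundle of simple groups on $Z$. In the diagram of $G_K$, they correspond to the components of the unmarked subdiagram which are joined to $i$.

For an edge $\{i,j\}$, identify a factor at $i$ with a factor at $j$ when they come from the same component for $G_{\{i,j\}}$. The two bundles are then canonically isomorphic. Suppose that a factor at $j$ is identified with factors at two different vertices $i$ and $k$. In the diagram of $G_{\{i,j,k\}}$, all three factors come from one component, which is joined to all three marked nodes. So $i$ and $k$ are adjacent, their factors are identified, and the three isomorphisms are compatible. Identification is thus an equivalence relation, and each class defines a bundle of full flag manifolds over $Z$. Let $\widetilde Z\to Z$ be the fiber product of these bundles.

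Fix $i\in I$. The bundles of the classes having a member at $i$ have, as their fiber product, the variety $\mathscr B_i\to Z^i$ of Borel subgroups of the groups $G_i$. Consider any other class, and a member of it at $j$. We claim that its group bundle is trivial on each $i$-fiber.
\begin{itemize}
\item If $j$ is adjacent to $i$, this holds because the corresponding component is not joined to $i$ in the diagram of $G_{\{i,j\}}$.
\item Otherwise, the $\{i,j\}$-residue is a product $F\times F'$. The subgroup $G_j\subset\Aut^\circ(F')$ is constant along $F$, since its conjugates form an affine variety.
\end{itemize}
The Lie algebra bundles of these classes therefore descend to $Z^i$. Hence $\widetilde Z=\mathscr B_i\times_{Z^i}Z'_i$ for a smooth projective $Z_i'\to Z^i$.

Each simple root of each $G_i$ now defines a smooth $\PP^1$-fibration of $\widetilde Z$. The fibers for the unmarked roots span $N_1(\widetilde Z/Z)$. Those for the marked roots map to a basis of $N_1(Z)$. By \cite[Theorem~A.1]{OSW}, a projective manifold of Picard number $n$ having $n$ contractions which are smooth $\PP^1$-fibrations with independent fiber classes is a full flag manifold. So $\widetilde Z$ is a full flag manifold, and its contraction $Z$ is rational homogeneous.
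\end{proof}

\begin{proof}[Proof of Theorem~\ref{MT}~{\rm (II)}]
By Proposition~\ref{prod}, $\Gamma(Z)$ is connected. Put $k=M(d,3)+3$. The valencies of $\Gamma(Z)$ are bounded by Corollary~\ref{fin}. So, for $N(d)$ large enough, there are two vertices at distance at least $k+2l(d,k)$. A shortest path between them is an induced subgraph. Applying Proposition~\ref{path} to its residues, we find a connected set of $k$ vertices whose residues are rational homogeneous. Let $J$ be a maximal connected set which contains it and has rational homogeneous residues.

Suppose $J\neq I$, and take $i\notin J$ adjacent to $J$. Let $K\subset J\cup\{i\}$ with $|K|\leq3$. Condition (a) of Proposition~\ref{hom} holds with $J_0=\emptyset$: for the vertex $i$ use $J$, and for a vertex $j\in J$ use $J\setminus\{j\}$. So the $K$-residues are rational homogeneous. By Proposition~\ref{glue}, so are the $(J\cup\{i\})$-residues, which contradicts the maximality of $J$. Hence $J=I$, and $Z$ is rational homogeneous.

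The last assertion of Theorem~\ref{MT} follows by applying (II) to the factors given by Proposition~\ref{prod}~(2).
\end{proof}

\end{document}
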